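\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\arxiv}[1]{\href{https://arxiv.org/abs/#1}{arXiv:\nolinkurl{#1}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}

\numberwithin{equation}{section}

\title{Critical Edge Sets, Colorings, and Templates\\ in Vertex-Critical Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
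\maketitle

\begin{abstract}
A set of edges in a graph is critical if its deletion lowers the
chromatic number. Let \(f_k(n)\) be the largest \(r\) for which some
\(k\)-vertex-critical graph on \(n\) vertices has no critical set of
at most \(r\) edges. Erd\H{o}s asked in 1985 whether \(f_k(n)\) tends
to infinity for each \(k\geq4\), and if so, how fast. We answer both
questions by proving that
\(f_k(n)=\Theta\bigl(n^{(k-3)/(k-2)}\bigr)\) for every fixed
\(k\geq4\). In particular, \(f_4(n)=\Theta(\sqrt n)\), which also
proves the remaining case of Dirac's 1970 conjecture on
vertex-critical graphs without critical edges. The previous bounds
for general \(n\) were \(\Omega(n^{1/3})\) for \(k\geq5\) and
\(O(n/(\log n)^c)\) for \(k\geq4\). Our graphs are lifts of
\((k-1)\)-chromatic templates. The matching upper bound combines
random sampling with a parity argument.
\end{abstract}

\section{Introduction}
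\label{sec:introduction}

Throughout, a graph is finite and has no loops or parallel edges.
We write \(\chi(G)\) for the chromatic number of \(G\) and \(N_G(v)\)
for the neighborhood of a vertex \(v\), and we put
\([m]=\{1,\ldots,m\}\). Implicit constants in asymptotic notation
depend only on \(k\).

A graph \(G\) is \emph{\(k\)-vertex-critical} if \(\chi(G)=k\) and
\(\chi(G-v)=k-1\) for all \(v\in V(G)\). A set \(R\subseteq E(G)\) is
\emph{critical} if \(\chi(G-R)<\chi(G)\), and an edge \(e\) is critical
if \(\{e\}\) is. Following Skottova and
Steiner~\cite{SkottovaSteiner2025}, a \emph{\((k,r)\)-graph} is a
\(k\)-vertex-critical graph with no critical set of at most \(r\)
edges. Let \(f_k(n)\) be the largest \(r\geq1\) for which there is a
\((k,r)\)-graph on \(n\) vertices, and put \(f_k(n)=0\) if there is no
such \(r\).

The three-vertex-critical graphs are the odd cycles, and all their
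edges are critical. In 1970, Dirac predicted a different behavior at
every larger chromatic number.

\begin{conjecture}[{Dirac; see \cite{Erdos1989}}]
\label{conjecture:dirac}
For every integer \(k\geq4\), some \(k\)-vertex-critical graph has no
critical edge.
\end{conjecture}

Brown~\cite{Brown1992} found an example for \(k=5\).
Lattanzio~\cite{Lattanzio2002} proved the conjecture whenever \(k-1\)
is composite, and Jensen~\cite{Jensen2002} proved it for all
\(k\geq5\). For \(k=4\), Jensen and Siggers~\cite{JensenSiggers2012}
showed that the proportion of critical edges can be arbitrarily small.

Erd\H{o}s posed a quantitative strengthening in 1985.

\begin{question}[{\cite{Erdos1989}; \cite[p.~66]{ChungGraham1998}}]
\label{question:erdos}
Let \(k\geq4\) be fixed. Does \(f_k(n)\) tend to infinity with \(n\)?
If it does, how fast does it grow?
\end{question}

Martinsson and Steiner~\cite{MartinssonSteiner2025} constructed
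\((k,r)\)-graphs when \(k\) is sufficiently large in terms of \(r\).
The closest earlier work is that of Skottova and
Steiner~\cite{SkottovaSteiner2025}. For each \(k\geq5\), they used
circulant graphs to prove \(f_k(n)=\Omega(n^{1/3})\), with the better
bound \(\Omega(n^{1/2})\) along an infinite sequence of orders. For
each \(k\geq4\), they used a regularity lemma to prove
\(f_k(n)=O(n/(\log n)^c)\), where \(c>0\) is an absolute constant.
They left open the case \(k=4\), as well as the growth rate for every
\(k\). In June 2026, Ferudun~\cite{Ferudun2026} still recorded
Conjecture~\ref{conjecture:dirac} as open for \(k=4\). Existence
results for \(k=4\) may have been announced informally since then, but
we have no source to cite, and we know of no earlier polynomial lower
bound on \(f_4\).

Our first theorem covers \(k=4\) and raises the exponent for every
\(k\geq5\).

\begin{theorem}
\label{thm:lower}
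For every integer \(k\geq4\), there is a constant \(c_k>0\) such that
every sufficiently large integer \(n\) is the order of a
\(k\)-vertex-critical graph in which every critical set has at least
\(c_kn^{(k-3)/(k-2)}\) edges.
\end{theorem}

The second theorem shows that this is best possible up to the constant.

\begin{theorem}
\label{thm:upper}
For every integer \(k\geq4\), every \(k\)-vertex-critical graph on
\(n\) vertices has a critical set of at most
\(2\ln(2k-2)\,n^{(k-3)/(k-2)}\) edges.
\end{theorem}

Together they answer both parts of Question~\ref{question:erdos}.

\begin{corollary}
\label{cor:main}
For every fixed integer \(k\geq4\),
\[
f_k(n)=\Theta\bigl(n^{(k-3)/(k-2)}\bigr).
\]
Consequently, \((k,r)\)-graphs exist for all \(k\geq4\) and
\(r\geq1\), and their minimum order is
\(\Theta\bigl(r^{(k-2)/(k-3)}\bigr)\). In particular,
Conjecture~\ref{conjecture:dirac} holds.
\end{corollary}

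The construction resembles the template lifting of Chen
and Wang~\cite[Section~2]{ChenWang2026}, who used it to build
tournaments that are critical for the clique number. Their template is
a tournament of clique number \(q\) equipped with coordinates, and its
lift contains many copies of it. In every order of the lift, some
vertex enlarges a clique found in one of the copies. The coordinates
supply \(q\)-colorings of all vertex-deleted subtournaments.

We use their terminology for graph coloring. Our template is a
\((k-1)\)-chromatic graph, and the vertices of its lift are the points
of boxes of dimension \(k-2\). For every \((k-1)\)-coloring of a copy
of the template, some vertex of the lift sees all the colors on that
copy. After one point is deleted, each other point of its box is
colored according to a coordinate in which the two points differ. The
abundance of copies now has a further use, since a small set of edges
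cannot meet all of them. Our lifts are not constructed as Cayley
graphs, and no result of~\cite{ChenWang2026} is needed.

Several ingredients are classical. Adding a vertex for each transversal
of a family of sets goes back to Zykov~\cite{Zykov1949}. Gadgets that
force one of many terminals to take an exceptional color underlie
Toft's dense critical graphs~\cite{Toft1970}. Encoding constraints by
lists is standard in hardness proofs, and the paths in
Section~\ref{sec:selectors} are forbidding paths of the kind used by
Bonsma and Cereceda~\cite{BonsmaCereceda2009}. The upper bound uses a
weak form of a theorem of Lov\'asz~\cite{Lovasz1979}, for which we
include a proof. The only result quoted without proof is the existence
of graphs with large girth and large chromatic number~\cite{Erdos1959}.

Section~\ref{sec:templates} defines templates and proves the lifting
lemma. Sections~\ref{sec:selectors} and~\ref{sec:core} build the parts
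of our templates, and Section~\ref{sec:assembly} assembles them to
prove Theorem~\ref{thm:lower}. Section~\ref{sec:upper} proves
Theorem~\ref{thm:upper}, independently of the construction, and deduces
Corollary~\ref{cor:main}.

\section{Templates and their lifts}
\label{sec:templates}

For the rest of the paper, fix \(k\geq4\) and put
\[
q=k-1\geq3,\qquad d=k-2\geq2.
\]
A \emph{coloring} always means a proper coloring with colors in
\(\Z_q=\{0,1,\ldots,d\}\). A set of \(q\) vertices is \emph{rainbow}
if it receives all \(q\) colors.

\begin{definition}[\(q\)-template]
\label{def:template}
Let \(H\) be a graph whose vertex set is partitioned into nonempty
independent sets \(W_j\), for \(j\in J\), called \emph{cells}. Suppose
that each \(j\in J\) is assigned a \emph{box}
\(B_j=[m_{j,1}]\times\cdots\times[m_{j,d}]\) and a set
\[
Z_j=\{z_j\}\cup\{z_j(i,s):i\in[d],\ s\in[m_{j,i}]\}
\subseteq V(H)\setminus W_j
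\]
of distinct vertices, called its \emph{probes}. For \(x\in B_j\), put
\[
S_j(x)=\{z_j,z_j(1,x_1),\ldots,z_j(d,x_d)\}.
\]
Let \(H_j\) be obtained from \(H\) by adding all edges between
\(W_{j'}\) and \(Z_{j'}\), for every \(j'\ne j\). These data form a
\emph{\(q\)-template} if the following conditions hold:
\begin{enumerate}[label=(T\arabic*)]
\item in every coloring of \(H\), some set \(S_j(x)\) is rainbow; and
\item for every \(j\in J\) and \(x\in B_j\), there is a coloring \(c\)
of \(H_j\) in which \(S_j(x)\) is rainbow, while all vertices of
\(Z_j\setminus S_j(x)\), and all neighbors in \(H_j\) of vertices of
\(W_j\), have the color \(c(z_j)\).
\end{enumerate}
\end{definition}

\begin{lemma}
\label{lem:lifting}
Let \(r\geq1\) be an integer, and suppose that a \(q\)-template
satisfies \(|B_j|\geq r|W_j|\) for all \(j\in J\). Then there is a
\((q+1)\)-vertex-critical graph of order \(\sum_{j\in J}|B_j|\) in
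which every critical set has at least \(r\) edges.
\end{lemma}

\begin{proof}
Let \(V(G)=\{(j,x):j\in J,\ x\in B_j\}\), and write \(S(t)=S_j(x)\) for
\(t=(j,x)\). Choose a map \(\pi:V(G)\to V(H)\) that sends
\(\{j\}\times B_j\) onto \(W_j\) for each \(j\), and whose fibers all
have size at least \(r\). Join \(t\) and \(t'\) in \(G\) when
\[
\pi(t)\pi(t')\in E(H),\qquad\text{or}\qquad
\pi(t')\in S(t),\qquad\text{or}\qquad
\pi(t)\in S(t').
\]
Since \(W_j\) is independent and disjoint from \(Z_j\), the set
\(\{j\}\times B_j\) is independent in \(G\). Hence so is every fiber.

Let \(R\subseteq E(G)\) with \(|R|<r\), and suppose that \(G-R\) has a
coloring. An edge of \(R\) has at most one end in any fiber. For each
\(w\in V(H)\), we can therefore choose \(t_w\in\pi^{-1}(w)\) incident
with no edge of \(R\). Giving \(w\) the color of \(t_w\) defines a
coloring of \(H\). By (T1), the set \(S(t)\) is rainbow for some
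\(t\in V(G)\). The vertex \(t\) is adjacent in \(G-R\) to \(t_w\) for
every \(w\in S(t)\), so it has neighbors of all \(q\) colors. This
contradiction shows that
\begin{equation}
\label{eq:robust}
\chi(G-R)\geq q+1\qquad\text{whenever }|R|<r.
\end{equation}

Now fix a vertex \((j,x)\), and let \(c\) be the coloring of \(H_j\)
given by (T2). Give each vertex \(t\) outside \(\{j\}\times B_j\) the
color \(c(\pi(t))\). The map \(\pi\) sends every edge between two such
vertices to an edge of \(H_j\), so none of these edges is
monochromatic.

For \(y\in B_j\setminus\{x\}\), choose \(i\) with \(y_i\ne x_i\), and
give \((j,y)\) the color \(c(z_j(i,x_i))\). Let \(t'\) be a neighbor of
\((j,y)\). Then \(t'\) lies outside \(\{j\}\times B_j\), and
\(\pi(t')\) either belongs to \(S_j(y)\) or is adjacent in \(H_j\) to
\(\pi(j,y)\in W_j\). By (T2), the color of \(t'\) is \(c(z_j)\), or is
\(c(z_j(i',x_{i'}))\) for some \(i'\) with \(y_{i'}=x_{i'}\). Since
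\(S_j(x)\) is rainbow and \(i'\ne i\), this differs from the color of
\((j,y)\). Thus \(G-(j,x)\) is \(q\)-colorable.

Taking \(R=\varnothing\) in \eqref{eq:robust}, we conclude that \(G\)
is \((q+1)\)-vertex-critical. The same inequality excludes critical
sets of fewer than \(r\) edges.
\end{proof}

We shall construct templates with \(O(m)\) vertices whose boxes have
\(\Theta(m^d)\) points in total, and take \(r=\Theta(m^{d-1})\). The
difficulty is that the cells cover all of \(H\). Thus (T2) also applies
to the probes and to every vertex used to enforce (T1).

\section{Palettes, selectors, and valves}
\label{sec:selectors}

Each vertex in the constructions below is assigned a \emph{side},
either \(0\) or \(1\). In a coloring, a vertex on side \(b\) is
\emph{default} if it has color \(b\), and \emph{reversed} if it has
color \(1-b\). A set is default if all its vertices are. Every edge
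introduced in this section joins opposite sides, so the default colors
are always proper on these edges.

A \emph{palette} \(P\) consists of vertices \(P(a)\) on side \(0\) and
\(P'(a)\) on side \(1\), for \(a\in\Z_q\), with edges \(P(a)P'(b)\) for
all \(a\ne b\). We call \(a\) the \emph{index} of \(P(a)\) and
\(P'(a)\). In a coloring, \(P\) is \emph{on} if
\(\{P(a):a\in\Z_q\}\) is rainbow. In that case \(P'(a)\) has the same
color as \(P(a)\) for every \(a\). The palette is \emph{standard} if
each of its vertices is colored by its index. Two palettes
\emph{agree} if their corresponding vertices have equal colors.

To give a vertex \(v\) the \emph{list \(\Lambda\subseteq\Z_q\) from
\(P\)} is to join \(v\) to those vertices of \(P\) on the opposite side
whose indices lie outside \(\Lambda\). When \(P\) is standard, these
edges are properly colored exactly when the color of \(v\) belongs to
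\(\Lambda\).

To \emph{link} \(P\) to a tuple \((t_a)_{a\in\Z_q}\) of vertices on
side \(0\) is to join \(P'(a)\) to \(t_b\) for all \(a\ne b\). If the
tuple is rainbow, then its coloring has a unique extension to \(P\), in
which both \(P(a)\) and \(P'(a)\) have the color of \(t_a\).

A \emph{fork} consists of an input palette \(P\), two output palettes
\(O_1,O_2\), and a path \(u_0v_1u_1v_2u_2\), all disjoint. The vertices
\(u_0,u_1,u_2\) are on side \(0\), and \(v_1,v_2\) are on side \(1\).
For \(s\in\{1,2\}\) and \(a\in\Z_q\), assign the following lists from
\(P\):
\[
u_0:\{1\},\qquad u_1:\{1,2\},\qquad u_2:\{2\},\qquad
v_s:\{0,1,2\},\qquad O_s(a):\{0,a\}.
\]
Also join \(v_s\) to \(O_s(a)\) for every \(a\ne0\). The
\(\lambda=4q+5\) vertices outside \(P\) are the \emph{own vertices} of
the fork. We number them by \emph{positions} in \([\lambda]\), in the
same way for all forks.

Let \(m\geq4\). Form a rooted binary tree with \(m\) leaves by dividing
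the leaves below each internal node as equally as possible between its
two children. Its depth is \(\lceil\log_2m\rceil\), and no leaf is a
child of the root. The \emph{\(m\)-selector} has one palette for each
node and one fork for each internal node. The input of this fork is the
palette of the node, and its outputs are the palettes of the two
children. The root palette is the \emph{input} of the selector, and the
leaf palettes are its \emph{outputs}. A fork at depth \(t\) has
\emph{level} \(\lceil\log_2m\rceil-t\geq1\).

Every vertex of the selector outside its input is an own vertex of
exactly one fork. The number of forks of level \(h\) is at most
\begin{equation}
\label{eq:levels}
2^{\lceil\log_2m\rceil-h}\leq2m\,2^{-h}.
\end{equation}
Two palettes are joined by an edge only when their nodes are adjacent
in the tree. Hence no edge joins two different outputs, and no edge
joins the input to an output.

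\begin{lemma}
\label{lem:selector}
Every selector has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item In every coloring in which the input is on, some output agrees
with the input.
\item For each output \(O\), there is a coloring in which the input and
\(O\) are standard, all other outputs are default, and at most one fork
of each level has an own vertex that is not default.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a coloring of one fork whose input is on. After permuting the
colors, we may assume that the input is standard. Let \(s\) be the
first index for which \(u_s\) has color \(2\). Then \(s\in\{1,2\}\) and
\(u_{s-1}\) has color \(1\), so \(v_s\) has color \(0\). The lists now
force \(O_s(a)\) to have color \(a\) for every \(a\). Thus \(O_s\)
agrees with the input. Repeating this argument down the tree proves (i).

A fork has a coloring with \(P\) and \(O_1\) standard and \(O_2\)
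default: color its path \(1,0,2,1,2\). It also has a coloring with
\(P\) and \(O_2\) standard and \(O_1\) default: color its path
\(1,2,1,0,2\). For (ii), use these colorings on the forks along the
branch from the root to \(O\), and give all remaining vertices their
default colors. Every fork off the branch is then entirely default, and
the forks on the branch have distinct levels.
\end{proof}

We say that the coloring in (ii) \emph{selects} \(O\).

The last gadget forces a palette to be on without prescribing its
colors. Let \(A\) and \(B\) be disjoint palettes. To form a
\emph{valve from \(A\) to \(B\)}, first add a new palette \(D\) linked
to \((A(a))_{a\in\Z_q}\). Then, for each \(a\in\Z_q\) and each pair
\(0\leq i<i'\leq d\), add a path
\[
B(i)\,y_1\,y_2\,y_3\,B(i')
\]
with three new vertices, where \(y_1,y_3\) are on side \(1\) and
\(y_2\) is on side \(0\). Give \(y_1,y_2,y_3\) the lists
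\(\{a,a+1\}\), \(\{a+1,a+2\}\), \(\{a+2,a\}\) from \(D\), respectively.
The colors \(a,a+1,a+2\) are distinct because \(q\geq3\). The
\emph{interior} of the valve consists of all the new vertices.

\begin{lemma}
\label{lem:valve}
A valve from \(A\) to \(B\) has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item In every coloring in which \(A\) is on, \(B\) is on.
\item Every coloring of \(A\cup B\) in which both palettes are on
extends to the interior.
\item Every coloring of \(A\cup B\) in which all vertices \(A(a)\) have
the same color \(e\) has an extension to the interior such that:
if \(e=0\), then \(D\) is default; and if \(B\) is default, then the
interior vertices outside \(D\) are default.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) and (ii), permute the colors so that \(A\) is standard. The
link then makes \(D\) standard. If \(B(i)\) and \(B(i')\) both had
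color \(a\), then on the corresponding path \(y_1\) would have color
\(a+1\) and \(y_3\) would have color \(a+2\). No color would remain for
\(y_2\). This proves (i).

For (ii), consider the path belonging to \(a,i,i'\). If \(B(i)\) has
color \(a\), then \(B(i')\) does not, and we color \(y_1,y_2,y_3\) with
\(a+1,a+2,a\). Otherwise, color \(y_1,y_2\) with \(a,a+1\), and give
\(y_3\) a color in \(\{a+2,a\}\) different from that of \(B(i')\).

For (iii), give color \(0\) to all interior vertices on side \(0\).
Give the vertices \(D'(a)\) color \(1\) if \(e\ne1\), and color \(2\)
if \(e=1\). Give each vertex \(y_1\) or \(y_3\) color \(1\), unless its
neighbor in \(B\) has color \(1\), in which case give it color \(2\).
\end{proof}

\section{The core}
\label{sec:core}

A selector has an effect only when its input is on. We now build a
graph, depending only on \(k\), in which at least one of several
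palettes must be on. Call a vertex on side \(b\) \emph{idle} in a
coloring if it has color \(b\) and all its neighbors have color
\(1-b\).

\begin{lemma}
\label{lem:rainbow-independent}
There is a triangle-free \(q\)-vertex-critical graph \(K\) such that
every coloring of \(K\) has a rainbow independent set.
\end{lemma}

\begin{proof}
Erd\H{o}s~\cite{Erdos1959} proved that there are graphs whose girth and
chromatic number both exceed any prescribed bound. Passing to an
induced subgraph, we obtain a \(q\)-vertex-critical graph \(K\) of
girth greater than \(2q^2\). Its minimum degree is at least
\(q-1\geq2\). Let \(\Delta\) be its maximum degree. Extend each of the
\(\Delta\) edges at a vertex of maximum degree to a nonbacktracking
walk of length \(q^2\). By the girth condition, these walks are paths
that share only their first vertex. Hence \(|V(K)|>\Delta q^2\).

In a coloring of \(K\), some color \(e\) therefore occurs more than
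\(\Delta q\) times. Some vertex of color \(e\) has neighbors of all
\(d\) other colors, since otherwise we could recolor the entire class
and use only \(q-1\) colors. Choose one such neighbor of each color.
These \(d\) vertices are independent, and together they have at most
\(d\Delta<\Delta q\) neighbors. A vertex of color \(e\) adjacent to
none of them completes a rainbow independent set.
\end{proof}

\begin{lemma}
\label{lem:core}
There are a graph \(F\) with a side assigned to each vertex, a finite
set \(\cM\), a partition \((F_\mu)_{\mu\in\cM}\) of \(V(F)\) with empty
parts allowed, and disjoint palettes \(P_\gamma\) in \(F\), for
\(\gamma\in\Gamma=\cM\times\Z_4\), with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item In every coloring of \(F\), some \(P_\gamma\) is on.
\item For each \(\gamma=(\mu,\ell)\in\Gamma\), the set \(F_\mu\) is
disjoint from \(P_\gamma\), and there is a coloring of \(F\) in which
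\(P_\gamma\) is standard, \(P_{\gamma'}\) is default for all
\(\gamma'\ne\gamma\), and every vertex of \(F_\mu\) is idle.
\end{enumerate}
\end{lemma}

\begin{proof}
Take \(K\) from Lemma~\ref{lem:rainbow-independent} and place all its
vertices on side \(0\). Let \(\cQ\) be the family of its independent
sets of size \(q\), each enumerated arbitrarily by \(\Z_q\). Put
\(\cM=(V(K)\cup\cQ)\times\{1,2\}\).

To construct \(F\), start with \(K\) and disjoint palettes
\(P_\gamma\), for \(\gamma\in\Gamma\). For each \(Q\in\cQ\), add a
\(|\Gamma|\)-selector \(X_Q\) with outputs \(A_{Q,\gamma}\), for
\(\gamma\in\Gamma\), and link its input to \(Q\). Finally, add a valve
from \(A_{Q,\gamma}\) to \(P_\gamma\) for every \(Q\) and \(\gamma\).

In a coloring of \(F\), some \(Q\in\cQ\) is rainbow, so the input of
\(X_Q\) is on. Lemma~\ref{lem:selector}(i) and
Lemma~\ref{lem:valve}(i) now give (i).

Define the partition as follows. Put each \(w\in V(K)\) in
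\(F_{(w,1)}\), and put the vertices of \(X_Q\) in \(F_{(Q,1)}\). For
\(\gamma'=(\mu',\ell')\), put \(P_{\gamma'}\) in any one part
\(F_\mu\) with \(\mu\ne\mu'\). Put the interior of the valve from
\(A_{Q,\gamma'}\) to \(P_{\gamma'}\) in a part \(F_\mu\) with
\(\mu\in\{(Q,1),(Q,2)\}\setminus\{\mu'\}\). The disjointness in (ii) is
immediate.

Fix \(\gamma=(\mu,\ell)\). Since \(K\) is \(q\)-vertex-critical, every
nonempty independent set of \(K\) is a color class in some coloring.
We can therefore color \(K\) as follows. If the first coordinate of
\(\mu\) is a vertex \(w\), let the class of color \(1\) be exactly
\(N_K(w)\), and let \(w\) have color \(0\). If it is a member of
\(\cQ\), let that set be the class of color \(0\).

Make \(P_\gamma\) standard and every other \(P_{\gamma'}\) default.
Color each selector \(X_Q\) according to the colors on \(Q\).
\begin{enumerate}[label=(\alph*)]
\item If color \(1\) is absent from \(Q\), make \(X_Q\) default.
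\item If color \(1\) occurs on \(Q\) but some color \(e\) does not,
give side \(0\) of \(X_Q\) color \(1\) and side \(1\) color \(e\).
\item If \(Q\) is rainbow, take the coloring that selects
\(A_{Q,\gamma}\), and permute its colors so that the input matches the
colors on \(Q\).
\end{enumerate}
In each case the edges of the link are properly colored. Side \(0\) of
every output \(A_{Q,\gamma'}\) is monochromatic, except that
\(A_{Q,\gamma}\) is on in case (c). Extend the coloring to these
exceptional valves by Lemma~\ref{lem:valve}(ii), and to all other
valves by Lemma~\ref{lem:valve}(iii).

It remains to check that the vertices of \(F_\mu\) are idle. For
\(\gamma'\ne\gamma\), every valve ending at \(P_{\gamma'}\) was colored
by Lemma~\ref{lem:valve}(iii). Thus \(P_{\gamma'}\) and all its
neighbors are default, and its vertices are idle.

Suppose that \(F_\mu\) contains \(w\in V(K)\). Then \(w\) has color
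\(0\), and its neighbors in \(K\) have color \(1\). An independent set
\(Q\) containing \(w\) avoids \(N_K(w)\), so it falls under case (a).
Hence the neighbors of \(w\) outside \(K\) also have color \(1\).

Any remaining vertex of \(F_\mu\) lies in \(X_Q\), or in the interior
of a valve from \(A_{Q,\gamma'}\) with \(\gamma'\ne\gamma\), where
\(Q\) is the first coordinate of \(\mu\). Here \(Q\) is default, and so
is \(X_Q\). By Lemma~\ref{lem:valve}(iii), the palette \(D\) of every
valve starting in \(X_Q\) is default, and those valves with
\(\gamma'\ne\gamma\) are entirely default. The vertex and all its
neighbors are therefore default. Its incident edges lie outside \(K\)
and so join opposite sides. Hence it is idle.
\end{proof}

\section{Critical graphs of every large order}
\label{sec:assembly}

Fix \(F\), \(\cM\), and \(\Gamma\) as in Lemma~\ref{lem:core}. For
\(\gamma=(\mu,\ell)\) and an integer \(t\), write
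\(\gamma+t=(\mu,\ell+t)\). We attach a group of selectors to each
palette \(P_\gamma\), and place the probes for the cells of group
\(\gamma-1\) in group \(\gamma\). This cyclic arrangement provides
probes for every cell, including the cells that contain probes.

Let \(L\) be a positive integer. For \(\gamma=(\mu,\ell)\in\Gamma\),
let \(J_\gamma\) consist of the \emph{ordinary indices}
\[
(\gamma,i,h,p),\qquad 0\leq i\leq d,\quad h\in[L],\quad p\in[\lambda],
\]
together with, when \(\ell=0\), the \emph{core indices}
\(v\in F_\mu\). Let \(J\) be the disjoint union of the sets
\(J_\gamma\). Suppose that integers \(m_{j,i}\), for \(j\in J\) and
\(i\in[d]\), are given and that
\begin{equation}
\label{eq:admissible}
4\leq m_{j,i}\leq2^L\quad\text{for all }j,i,
\qquad\qquad
4\leq|J_\gamma|\leq2^L\quad\text{for all }\gamma.
\end{equation}
Their values will be chosen at the end of the section.

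The graph \(H\) is obtained from \(F\) by adding the following for each
\(\gamma\in\Gamma\):
\begin{enumerate}[label=(\arabic*)]
\item a selector of \emph{direction} \(0\), with input \(P_\gamma\) and
outputs \(I_j\), for \(j\in J_\gamma\);
\item for each \(j\in J_\gamma\) and \(i\in[d]\), a selector of
\emph{direction} \(i\), with input \(I_j\) and outputs \(O_{j,i,s}\),
for \(s\in[m_{j,i}]\); and
\item for each triple \((i,h,p)\) with \(0\leq i\leq d\), \(h\in[L]\),
and \(p\in[\lambda]\), one isolated vertex, on the same side as
position \(p\) of a fork.
\end{enumerate}
In each selector, all vertices outside the input are new. The
\emph{group} \(V_\gamma\) is the set of vertices added for \(\gamma\);
it does not include \(P_\gamma\). For \(j\in J_\gamma\), the
\emph{bank} of \(j\) is the union of the \(d\) selectors with input
\(I_j\). It is contained in \(V_\gamma\). By the remark following
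\eqref{eq:levels}, no edge joins two different banks, and no edge joins
a bank to \(F\). Every edge of \(H\) outside \(F\) joins opposite sides.

Let \(U_\gamma(i,h,p)\) consist of the isolated vertex of \(V_\gamma\)
added for \((i,h,p)\), together with the own vertices in position \(p\)
of all forks of level \(h\) in the selectors of direction \(i\) added
for \(\gamma\). By \eqref{eq:admissible}, all levels belong to \([L]\).
These sets therefore partition \(V_\gamma\). Define the cells by
\[
W_{(\gamma,i,h,p)}=U_{\gamma-1}(i,h,p),
\qquad\qquad W_v=\{v\}\quad\text{for }v\in V(F).
\]
They partition \(V(H)\) into nonempty independent sets, each contained
in one side.

Let \(b_j\in\{0,1\}\) be the side opposite to \(W_j\), and let \(\tau\)
be the permutation of \(\Z_q\) that exchanges \(0\) and \(1\) and fixes
the other colors. Define the probes by
\[
\begin{aligned}
z_j&=I_j(0), & z_j(i,s)&=O_{j,i,s}(i) &&\text{if }b_j=0,\\
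z_j&=I_j'(1), & z_j(i,s)&=O_{j,i,s}'(\tau(i)) &&\text{if }b_j=1.
\end{aligned}
\]
Thus \(Z_j\) lies on side \(b_j\) of the bank of \(j\), and it is
disjoint from \(W_j\). The \(q\) vertices of any set \(S_j(x)\) have
distinct palette indices, and \(z_j\) has index \(b_j\).

\begin{proposition}
\label{prop:template}
Whenever \eqref{eq:admissible} holds, these cells and probes, with the
boxes \(B_j=[m_{j,1}]\times\cdots\times[m_{j,d}]\), make \(H\) a
\(q\)-template.
\end{proposition}

\begin{proof}
In a coloring of \(H\), some \(P_\gamma\) is on, by
Lemma~\ref{lem:core}(i). By Lemma~\ref{lem:selector}(i), some \(I_j\)
with \(j\in J_\gamma\) is on, and for each \(i\in[d]\) some output
\(O_{j,i,x_i}\) agrees with \(I_j\). Since the vertices of \(S_j(x)\)
have distinct palette indices, this set is rainbow. This proves (T1).

For (T2), fix \(\gamma=(\mu,\ell)\), \(j\in J_\gamma\), and
\(x\in B_j\). We first define a coloring \(c_0\) of \(H\). Color \(F\)
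as in Lemma~\ref{lem:core}(ii) for \(\gamma\). In the selector with
input \(P_\gamma\), select \(I_j\). For each \(i\in[d]\), select
\(O_{j,i,x_i}\) in the selector of direction \(i\) with input \(I_j\).
Every other selector added to \(F\) has a default input, so we may make
all remaining vertices default. Lemmas~\ref{lem:selector}(ii)
and~\ref{lem:core}(ii) give the following facts about \(c_0\).
\begin{enumerate}[label=(\alph*)]
\item Every vertex that is not default lies in \(V_\gamma\) or in
\(V(F)\setminus F_\mu\).
\item Every cell contains at most one vertex that is not default.
Indeed, cells in \(F\) are singletons, and in \(V_\gamma\) only one
selector of each direction has own vertices that are not default.
\item The bank of every index \(j'\ne j\) is default.
\item The set \(S_j(x)\) is rainbow, and \(z_j\) and all vertices of
\(Z_j\setminus S_j(x)\) have color \(b_j\).
\end{enumerate}

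Call an index \(j'\ne j\) \emph{exposed} if \(W_{j'}\) contains a
vertex that is reversed in \(c_0\). Obtain \(c\) from \(c_0\) by giving
color \(2\) to all of \(Z_{j'}\), for every exposed \(j'\). By (a), the
cell of an exposed index lies in \(V_\gamma\), or in \(F_{\mu'}\) for
some \(\mu'\ne\mu\). Its probes then lie in \(V_{\gamma+1}\) or in
\(V_{(\mu',0)}\), respectively. Since \(\gamma+1\), \(\gamma\),
\(\gamma-1\), and \(\gamma-2\) are distinct, it follows that
\begin{equation}
\label{eq:unchanged}
c=c_0\quad\text{on}\quad
V(F)\cup V_\gamma\cup V_{\gamma-1}\cup V_{\gamma-2}.
\end{equation}
In particular, (d) also holds for \(c\).

We show that \(c\) is a coloring of \(H_j\). No two probes are adjacent
in \(H\), because probes in one bank lie on one side and no edge joins
different banks. The neighbors in \(H\) of a recolored probe lie in its
own group, which is not \(V_\gamma\). They are default in \(c_0\) and
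are not recolored, so none has color \(2\). Thus \(c\) is a coloring of
\(H\).

Now consider the edges between \(W_{j'}\) and \(Z_{j'}\), where
\(j'\ne j\). If \(j'\) is exposed, then (b) shows that \(c_0\) uses
only the colors \(0\) and \(1\) on \(W_{j'}\). By
\eqref{eq:unchanged}, so does \(c\), while \(Z_{j'}\) has color \(2\).
If \(j'\) is not exposed, then \(Z_{j'}\) has color \(b_{j'}\) by (c).
No vertex of \(W_{j'}\) has this color in \(c_0\), and the recoloring
introduces only color \(2\). In both cases no edge between the two sets
is monochromatic.

It remains to show that every neighbor of \(W_j\) in \(H_j\) has color
\(b_j\). Suppose first that \(j\) is a core index, so that
\(W_j=\{v\}\) with \(v\in F_\mu\). Since \(v\) is not a probe, it has
the same neighbors in \(H_j\) as in \(H\). Its neighbors in \(F\) have
color \(b_j\), because \(v\) is idle in the coloring of \(F\). If it
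has other neighbors, then \(v\in P_{\gamma'}\) for some \(\gamma'\),
and \(\gamma'\ne\gamma\) by Lemma~\ref{lem:core}(ii). These neighbors
lie on side \(b_j\) of \(V_{\gamma'}\) and belong to no bank. They are
therefore default in both \(c_0\) and \(c\).

Suppose next that \(j\) is ordinary, so that
\(W_j\subseteq V_{\gamma-1}\). The neighbors of \(W_j\) in \(H\) lie on
side \(b_j\) of \(V_{\gamma-1}\cup P_{\gamma-1}\). Any further neighbor
in \(H_j\) belongs to a cell \(W_{j'}\) for which \(Z_{j'}\) meets
\(W_j\). Such a cell lies on side \(b_j\). Moreover,
\(j'\in J_{\gamma-1}\), so \(W_{j'}\subseteq V_{\gamma-2}\cup F_\mu\).
Thus every neighbor of \(W_j\) in \(H_j\) lies on side \(b_j\) of
\[
V_{\gamma-1}\cup P_{\gamma-1}\cup V_{\gamma-2}\cup F_\mu.
\]
This set is default in \(c_0\), by (a) and Lemma~\ref{lem:core}(ii),
and it remains default in \(c\) by \eqref{eq:unchanged}. This proves
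(T2).
\end{proof}

It remains to choose the boxes. Cells of higher level are smaller and
need smaller boxes. The resulting side lengths form a geometric series,
so the number of levels causes no logarithmic loss.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Put
\[
C_0=2^d(d+1)\lambda|\Gamma|,\qquad C=C_0+|V(F)|+d2^d+1.
\]
These constants depend only on \(k\). For sufficiently large \(n\), let
\[
m=\bigl\lfloor(n/C)^{1/d}\bigr\rfloor,\qquad
L=\bigl\lceil\log_2(2^dCm)\bigr\rceil.
\]
Then \(Cm^d\leq n\leq2^dCm^d\) and \(2^L=O(m)\).

For an ordinary index \(j=(\gamma,i,h,p)\), let all side lengths of
\(B_j\) be \(\lceil m2^{-h/d}\rceil\). Since \(h\leq L\) and
\(d\geq2\), we have \(m2^{-h/d}=\Omega(\sqrt m)\). For large \(n\), the
side length is therefore at least \(4\) and at most
\(\min\{m,2m2^{-h/d}\}\). In particular,
\begin{equation}
\label{eq:box-size}
m^d2^{-h}\leq|B_j|\leq2^dm^d2^{-h}.
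\end{equation}
Summing over the ordinary indices shows that their boxes have at most
\(C_0m^d\) points in total.

We use the core indices to make the total exactly \(n\). Choose
distinct vertices \(w_0,\ldots,w_{d-1}\) of \(F\), and let
\(B_v=[m]^d\) for every other \(v\in V(F)\). For \(0\leq t\leq d-1\),
let
\[
B_{w_t}=[m]^{d-1-t}\times[m+1]^t\times[s_t],
\]
where \(s_{d-1},\ldots,s_0\) are chosen in this order. Let \(n_t\) be
\(n\) minus the total size of all boxes fixed before \(B_{w_t}\). We
maintain that \(m^{d-1-t}\) divides \(n_t\), which is trivial for
\(t=d-1\). For \(t\geq1\), choose \(s_t\) with
\[
m\leq s_t<2m,\qquad s_t\equiv n_t/m^{d-1-t}\pmod m.
\]
Then \(n_{t-1}=n_t-s_tm^{d-1-t}(m+1)^t\) is divisible by \(m^{d-t}\),
and \(|B_{w_t}|\leq2^dm^d\). Finally, put \(s_0=n_0/m^{d-1}\). The
choice of \(C\) gives \(m^d\leq n_0\leq n\), so
\(m\leq s_0\leq2^dCm\). We now have \(\sum_{j\in J}|B_j|=n\).

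All side lengths lie between \(4\) and \(2^L\). Also,
\(4\leq|J_\gamma|=O(\log m)\), so \(|J_\gamma|\leq m\leq2^L\) for large
\(n\). Hence \eqref{eq:admissible} holds, and
Proposition~\ref{prop:template} gives a \(q\)-template.

We next bound its cells. For each \(\gamma\), the selector of direction
\(0\) has at most \(m\) outputs. For \(i\in[d]\), the total number of
outputs of the selectors of direction \(i\) is
\[
\sum_{j\in J_\gamma}m_{j,i}
\leq(d+1)\lambda\sum_{h\geq1}2m2^{-h/d}+|V(F)|\,2^dCm=O(m).
\]
By \eqref{eq:levels}, for every \(0\leq i\leq d\),
\[
|U_\gamma(i,h,p)|\leq1+O(m2^{-h})=O(m2^{-h}),
\]
where the last step uses \(2^h\leq2^L=O(m)\). Together with
\eqref{eq:box-size}, this gives \(|B_j|/|W_j|=\Omega(m^{d-1})\),
uniformly over the ordinary indices. For a core index, the ratio is at
least \(m^d\).

Lemma~\ref{lem:lifting} therefore applies with an integer
\(r=\Omega(m^{d-1})=\Omega(n^{(d-1)/d})\). Since \(q+1=k\) and
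\((d-1)/d=(k-3)/(k-2)\), it produces the required graph on \(n\)
vertices.
\end{proof}

\section{Small critical edge sets}
\label{sec:upper}

A \(q\)-uniform hypergraph is a \emph{\(q\)-forest} if each of its
edges is the only rainbow edge under some assignment of \(q\) colors to
the vertices. Lov\'asz~\cite{Lovasz1979} proved that a \(q\)-forest on
\(s\) vertices has at most \(\binom{s-1}{q-1}\) edges. We need only the
following weaker bound, which comes from the parity count familiar from
Sperner's lemma.

\begin{lemma}
\label{lem:forest}
Let \(E_1,\ldots,E_t\) be \(q\)-subsets of a finite set \(S\), and let
\(c_1,\ldots,c_t:S\to\Z_q\) be maps such that \(E_u\) is rainbow under
\(c_v\) exactly when \(u=v\). Then \(t\leq\binom{|S|}{d}\).
\end{lemma}

\begin{proof}
Consider vectors over \(\mathbb F_2\) with one coordinate for each
\(d\)-subset \(D\) of \(S\). Let \(\alpha_u\) be the indicator of the
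condition \(D\subseteq E_u\), and let \(\beta_v\) be the indicator of
the condition \(c_v(D)=\{1,\ldots,d\}\). The number of sets \(D\)
satisfying both is one if \(E_u\) is rainbow under \(c_v\), two if
\(c_v(E_u)=\{1,\ldots,d\}\), and zero otherwise. Hence
\(\alpha_u\cdot\beta_v=1\) exactly when \(u=v\), and
\(\alpha_1,\ldots,\alpha_t\) are linearly independent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let \(G\) be a \(k\)-vertex-critical graph on \(n\) vertices, and let
\(r\geq1\) be the minimum size of a critical set. For each vertex
\(v\), fix a coloring \(c_v\) of \(G-v\). Every color \(a\) occurs on
at least \(r\) neighbors of \(v\). Indeed, after deleting the edges
from \(v\) to its neighbors of color \(a\), we can give \(v\) that
color.

Put \(p=\ln(2q)/r\). If \(p>1/2\), then \(r<2\ln(2q)\), and we are
done. Otherwise, form a random set \(S\subseteq V(G)\) by including
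each vertex independently with probability \(p\). Call \(v\)
\emph{good} if \(v\notin S\) and \(c_v\) uses all \(q\) colors on
\(S\cap N_G(v)\). These two events are independent, so \(v\) is good
with probability at least
\[
(1-p)\bigl(1-q(1-p)^r\bigr)\geq\tfrac12\bigl(1-qe^{-pr}\bigr)=\tfrac14.
\]

For each good \(v\), choose a \(q\)-set \(E_v\subseteq S\cap N_G(v)\)
that is rainbow under \(c_v\). Since \(v\notin S\), the map \(c_v\) is
defined on all of \(S\). If \(u\ne v\) is also good, then \(u\) is
adjacent in \(G-v\) to every vertex of \(E_u\). Thus \(c_v\) does not
use the color \(c_v(u)\) on \(E_u\), and \(E_u\) is not rainbow under
\(c_v\). By Lemma~\ref{lem:forest}, at most \(\binom{|S|}{d}\) vertices
are good. Taking expectations gives
\[
\frac n4\leq\mathbb E\binom{|S|}{d}=\binom nd p^d\leq(np)^d.
\]
Since \(d\geq2\), it follows that \(p\geq\frac12n^{-(d-1)/d}\).
Therefore \(r\leq2\ln(2q)\,n^{(d-1)/d}\), as required.
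\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Put \(\theta=(k-3)/(k-2)\). Theorem~\ref{thm:lower} gives
\(f_k(n)\geq c_kn^\theta-1\) for all large \(n\), and
Theorem~\ref{thm:upper} gives \(f_k(n)<2\ln(2k-2)\,n^\theta\) for all
\(n\). By the first inequality, there is a constant \(C_k\) such that a
\((k,r)\)-graph of order \(n\) exists whenever \(r\geq1\) and
\(n\geq C_kr^{1/\theta}\). By the second, every \((k,r)\)-graph has
\(\Omega(r^{1/\theta})\) vertices. The case \(r=1\) is
Conjecture~\ref{conjecture:dirac}.
\end{proof}

\end{document}
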